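\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title[The Brezis--Nirenberg problem in three-dimensional convex domains]
{Infinitely many solutions and energy curves for the Brezis--Nirenberg problem in three-dimensional convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet problem for $-\Delta u=\mu u+u^5$ in a smooth bounded convex domain of $\R^3$, with no symmetry assumption. We prove that it has infinitely many sign-changing solutions for every $\mu>0$ which is not an eigenvalue of the Laplacian, and in particular for every $0<\mu<\lambda_1$. The same holds in any smooth bounded domain where the length of interior chords has a strict local extremum. The critical values that we find form continuous \emph{energy curves}, whose asymptotic behaviour is determined. The solutions are chains of $k$ sign-changing bubbles, which interact like dipoles and line up along an extremal chord. The main point is that one arrangement of these dipoles is nondegenerate at all wavelengths, uniformly in $k$.
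\end{abstract}

\maketitle
\begin{center}
\begin{minipage}{12cm}
\tableofcontents
\end{minipage}
\end{center}

\section{Introduction}

Let $\Omega\subset\R^N$, $N\ge3$, be a smooth bounded domain and let $2<s\le 2^*$. The solutions of $-\Delta u=\mu u+|u|^{s-2}u$ in $H^1_0(\Omega)$ are the critical points of
$$\Phi_\mu(u)=\frac12\|\nabla u\|_2^2-\frac\mu2\|u\|_2^2-\frac1s\|u\|_s^s .$$
They can be studied for all $\mu$ at once through the set
$$\mathcal S:=\{(\mu,c)\in\R^2:\ \Phi_\mu'(u)=0 \mbox{ and } \Phi_\mu(u)=c \mbox{ for some } u\ne0\}.$$
For $s<2^*$, Ramos Quoirin, Siciliano and Silva \cite{RSS} combined the nonlinear Rayleigh quotient of \cite{Il} with Ljusternik--Schnirelman theory. They showed that $\mathcal S$ contains a sequence of continuous \emph{energy curves}, which meet every vertical line at arbitrarily high levels. Their argument needs the compactness of the Sobolev embedding.

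We are concerned with the critical exponent in dimension three, that is, with the Brezis--Nirenberg problem
\begin{equation}\label{BN}
\begin{cases}
-\Delta u=\mu u+u^5 &\mbox{ in }\Omega\subset\R^3,\\
u=0&\mbox{ on }\partial\Omega .
\end{cases}
\end{equation}
From now on $N=3$ and $s=6$, except in the next paragraph.

For $N\ge4$ and $s=2^*$, a nontrivial solution exists for every $\mu>0$ outside the spectrum \cite{BN,CFP}. There are several solutions \cite{CW}, and infinitely many if $N\ge7$ \cite{DS} or if $\Omega$ has suitable symmetries \cite{FJ}.

In dimension three, variational methods give solutions only in certain ranges of $\mu$, lying to the left of the eigenvalues \cite{BN,CFS,Dr,CP}. If $\Omega$ is strictly star-shaped, there is no positive solution for small $\mu$ \cite{BN}. Whether the ball carries any nontrivial solution for $0<\mu<\lambda_1/4$ is the first problem in Brezis' list \cite{Br}. It was solved by Sun, Wei and Yang \cite{SWY}, who found infinitely many solutions in the ball for every $\mu>0$. They also treated rectangular boxes, see the account in \cite{LVWW}. These results rely on the symmetry of the domain. The same statement is proposed in \cite{SWY} as an open problem for strictly star-shaped domains. It is raised again in \cite[Open question 2]{LVWW} for general domains, which are allowed to be convex if necessary. As far as we know, no domain of $\R^3$ without symmetry was known in which \eqref{BN} has infinitely many solutions for a given $\mu>0$.

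\subsection{Main result}
By a \emph{chord} of $\Omega$ we mean a pair of distinct points $p,q\in\partial\Omega$ such that the open segment $(p,q)$ lies in $\Omega$ and is transversal to $\partial\Omega$ at both ends. Chords form an open subset of $\partial\Omega\times\partial\Omega$. We write $\ell=|p-q|$ and assume:

\begin{enumerate}[label=(H),ref=H]
\item\label{H} There is a nonempty open set $\mathcal U\subset\partial\Omega\times\partial\Omega$, whose closure consists of chords, such that the maximum (respect. minimum) $\ell_0$ of $\ell$ over $\overline{\mathcal U}$ is attained only at points of $\mathcal U$.
\end{enumerate}
No nondegeneracy is required. Every smooth bounded convex domain satisfies \eqref{H}, with $\ell_0=\operatorname{diam}\Omega$.

\begin{theorem}\label{THM1}
Let $\Omega\subset\R^3$ be a smooth bounded domain satisfying \eqref{H}, for instance a convex one. If $\mu>0$ is not a Dirichlet eigenvalue of $-\Delta$, then \eqref{BN} has a sequence of sign-changing solutions $u_k$ with $\Phi_\mu(u_k)\to+\infty$.
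\end{theorem}

\subsection{Energy curves}
Theorem \ref{THM1} follows from a more precise statement about $\mathcal S$.

\begin{theorem}\label{THM2}
There are constants $E,\Lambda>0$, independent of the domain, with the following property. Assume \eqref{H} and let $\mathcal I\subset(0,\infty)$ be a compact interval containing no eigenvalue. Then for every large integer $k$ there is a continuous map $c_k:\mathcal I\to\R$ such that:
\begin{enumerate}
\item for every $\mu\in\mathcal I$, problem \eqref{BN} has a sign-changing solution $u_{k,\mu}$ with $\Phi_\mu(u_{k,\mu})=c_k(\mu)$;
\item $c_k(\mu)=kE-\Lambda\,\ell_0^6\,\mu^3k^{-5}+O(k^{-6})$, uniformly in $\mathcal I$;
\item up to a subsequence, $k^{-1}u_{k,\mu}^6\,dx$ converges weakly to the uniform measure of mass $3E$ on a chord of length $\ell_0$.
\end{enumerate}
\end{theorem}

The intermediate value theorem then gives solutions with prescribed energy.

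\begin{corollary}
Let $\mathcal I=[\mu_1,\mu_2]$ be as above, with $\mu_1<\mu_2$, and let $k$ be large. Then $c_k(\mu_2)<c_k(\mu_1)$. For every $c$ between these two values, the system $\Phi_\mu'(u)=0$, $\Phi_\mu(u)=c$ has a solution $(\mu,u)$ with $\mu\in\mathcal I$ and $u$ sign-changing.
\end{corollary}

\begin{remark}\rm
Theorem \ref{THM1} answers the three-dimensional convex case of the question in \cite{LVWW} for all $\mu$ outside the spectrum. We do not treat the eigenvalues, nor domains which fail \eqref{H}. In particular, the problem stated in \cite{SWY} is settled only for star-shaped domains that satisfy \eqref{H}.
\end{remark}

Let us describe the method and its origins. The building block is the nodal solution of del Pino, Musso, Pacard and Pistoia \cite{DMPP}, which is nondegenerate by a theorem of Musso and Wei \cite{MW}. From \cite{SWY} we take the idea of inverting it at a point of its nodal set, so that it decays like a dipole, and of using $k$ alternating copies of size $k^{-3}$. The use of $k$ as the large parameter goes back to \cite{WY}. For subcritical equations, many-peak solutions without symmetry were built in \cite{DWY}, and rows of peaks along a chord in \cite{AMW}.

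In \cite{SWY} symmetry reduces the problem to one bubble in a sector. Here all $10k$ parameters are free, and the reduced functional is a strongly indefinite energy of long range for $k$ charges and dipoles. We place the dipoles on a chord, perpendicular to it and with alternating orientations. We show that the Hessian at this configuration has no zero crossing at any wavelength (Proposition \ref{hess}). Three groups of variables remain, all of them degenerate or nearly so: the twist of the chain, the shapes of the bubbles, and the chord itself. They are handled together by a minimax argument.

\subsection*{Outline of the paper}
In Section \ref{sec:app} we check \eqref{H} for some classes of domains. Section \ref{sec:abs} contains the minimax lemma. In Section \ref{sec:chain} we define the chains, and in Section \ref{sec:red} we reduce \eqref{BN} to a finite-dimensional problem. This problem is studied in Section \ref{sec:fin}, where Theorems \ref{THM1} and \ref{THM2} are proved. The Appendix contains the inequalities for trigonometric series that we need.

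\subsection*{Notation}
\begin{itemize}
\item $C,c$ are positive constants. They, and the symbols $O$ and $o$, are uniform in $\mu\in\mathcal I$ and in all the parameters of the chain. The integer $k$ is always large.
\item $L=\log k$, $r=k^{-2/5}$ and $R=k^{-1/4}$.
\item $\eta=\sum_{n\ge1}(-1)^{n+1}n^{-3}=\frac34\zeta(3)$.
\item $x=(x',x_3)\in\R^2\times\R$, and $e_1,e_2,e_3$ is the canonical basis.
\item $\|u\|=\|\nabla u\|_2$ for functions, and $\Gamma f=(4\pi|\cdot|)^{-1}*f$.
\end{itemize}

\section{Applications to some classes of domains}\label{sec:app}

\begin{theorem}
Let $\Omega\subset\R^3$ be a smooth bounded domain. Then \eqref{H} holds, and hence so do the conclusions of Theorems \ref{THM1} and \ref{THM2}, in each of the following cases:
\begin{enumerate}
\item $\Omega$ is convex;
\item $\Omega=-\Omega$ and $\Omega$ is strictly star-shaped with respect to the origin;
\item $\partial\Omega$ is disconnected.
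\end{enumerate}
\end{theorem}

\begin{proof}
In the first two cases consider the compact set of pairs $p,q\in\partial\Omega$ with $|p-q|=\operatorname{diam}\Omega$. The segment $[p,q]$ is normal to $\partial\Omega$ and points into $\Omega$ at both ends. In case (1) its interior lies in $\Omega$ by convexity. In case (2) we have $q=-p$, and it lies in $\Omega$ by star-shapedness. So we may take for $\mathcal U$ a small neighbourhood of this compact set.

In case (3) consider the pairs lying in different components of $\partial\Omega$ at the least possible distance. By minimality the open segment misses $\partial\Omega$ and is normal to it at the ends. It cannot lie outside $\overline\Omega$, because every component of $\R^3\setminus\overline\Omega$ has connected boundary. We conclude as before.
\end{proof}

\section{An abstract minimax result}\label{sec:abs}

The next lemma is a variant of the isolating block method \cite{Co}, in which one variable is controlled only through the values of the function.

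Let $\mathcal B$ be a compact subset of a smooth manifold, with topological boundary $\partial\mathcal B$. Let $N_+$ and $N_-$ be finite products of compact smooth manifolds with possibly empty boundary, and assume $\partial N_-\neq\emptyset$. A \emph{face} of $N_\pm$ is the set where one given factor lies on its boundary. Put
$$\mathcal N=\mathcal B\times N_+\times N_-,\qquad \mathcal N^-=\mathcal B\times N_+\times\partial N_- .$$
Let $\mathcal H$ be the set of continuous maps $h:N_-\to\mathcal N$ whose last component is the identity on $\partial N_-$. A compact manifold does not retract onto its boundary, so $h(N_-)\not\subset\mathcal N^-$ for every $h\in\mathcal H$. For $F\in C(\mathcal N)$ we set
$$c(F):=\inf_{h\in\mathcal H}\ \sup_{h(N_-)\setminus\mathcal N^-}F .$$
Clearly $\min F\le c(F)\le\max F$ and $|c(F)-c(F')|\le\max|F-F'|$.

\begin{lemma}\label{minimax}
Let $F$ be smooth near $\mathcal N$ and assume:
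\begin{enumerate}[label=(F\arabic*),ref=F\arabic*]
\item\label{F1} at each point of $\mathcal B\times\partial(N_+\times N_-)$ there is a vector $V$ with $dF[V]<0$ which points strictly inward across all the faces of $N_+$, and strictly outward across all the faces of $N_-$, that contain this point;
\item\label{F2} for some $\omega_0\in\mathcal B$, $\ \max_{\{\omega_0\}\times N_+\times N_-}F<\inf_{\partial\mathcal B\times N_+\times N_-}F$.
\end{enumerate}
Then $F$ has a critical point in $\mathcal N$ at the level $c(F)$.
\end{lemma}

\begin{proof}
Write $c=c(F)$ and suppose that there is no such point. By \eqref{F2}, $c$ is smaller than the infimum appearing there. So for some $\epsilon>0$ the compact set $K=\mathcal N\cap\{|F-c|\le\epsilon\}$ contains no critical point and does not meet $\partial\mathcal B\times N_+\times N_-$.

The conditions on $V$ in \eqref{F1} are open and convex. A partition of unity therefore gives a smooth field $V$ near $K$ which satisfies them on the faces and has $dF[V]<0$ on $K$. An orbit starting in $K$ cannot leave through a face of $N_+$. Hence it reaches $\mathcal N^-\cup\{F\le c-\epsilon\}$ in finite time, and by transversality this time is continuous.

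Stopping the orbits at that time gives a retraction $\pi$ of $\mathcal N^-\cup\{F\le c+\epsilon\}$ onto $\mathcal N^-\cup\{F\le c-\epsilon\}$. If $h\in\mathcal H$ takes values in the first set, then $\pi\circ h\in\mathcal H$ contradicts the definition of $c$.
\end{proof}

\section{Chains of dipoles}\label{sec:chain}

\subsection{The building block}
We use the following known result.

\begin{proposition}[\cite{DMPP,MW}]\label{MW}
The equation $-\Delta Q=Q^5$ has a sign-changing solution $Q\in D^{1,2}(\R^3)$ which is nondegenerate. That is, the space $\mathcal Z(Q)$ of solutions $Z\in D^{1,2}(\R^3)$ of $-\Delta Z=5Q^4Z$ is spanned by
$$\partial_jQ,\quad \tfrac12Q+x\cdot\nabla Q,\quad x_i\partial_jQ-x_j\partial_iQ,\quad |x|^2\partial_jQ-2x_j\,x\cdot\nabla Q-x_jQ .$$
\end{proposition}

Under stereographic projection, $Q$ and the elements of $\mathcal Z(Q)$ correspond to real analytic functions on the sphere $S^3$. For $\xi\in\R^3$ set
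$$Q^\xi(y):=\frac1{|y|}\,Q\Big(\xi+\frac y{|y|^2}\Big).$$
This is again a nondegenerate solution, and it is smooth in $(\xi,y)$. At infinity
$$Q^\xi(y)=Q(\xi)|y|^{-1}+\nabla Q(\xi)\cdot y\,|y|^{-3}+O(|y|^{-3}),$$
and this expansion can be differentiated. Green's formula gives
\begin{equation}\label{mom0}
\int (Q^\xi)^5=4\pi Q(\xi),\qquad \int y\,(Q^\xi)^5=4\pi\nabla Q(\xi).
\end{equation}
Replacing $Q$ by some $Q^\xi$ with $Q(\xi)\ne0$, we may assume that $\{Q=0\}$ is compact. We set $E=\frac13\int Q^6$. A \emph{bubble} is a function
\begin{equation}\label{bubble}
\pm\,\delta^{-1/2}\,Q^\xi\big(O^T(x-x_0)/\delta\big),\qquad (x_0,\delta,O,\xi)\in\R^3\times(0,\infty)\times SO(3)\times\R^3 .
\end{equation}
By Proposition \ref{MW}, the derivatives of a bubble with respect to these ten parameters span its kernel $\mathcal Z$.

The analytic surface $\mathcal M=\{Q=0,\ \nabla Q\ne0\}$ is nonempty by Hopf's lemma. On $\mathcal M$ we set
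$$\mathbf n=\frac{\nabla Q}{|\nabla Q|},\qquad \alpha=(4\pi|\nabla Q|)^{-2/3},\qquad \kappa(\xi)=\alpha(\xi)^2\int (Q^\xi)^2 .$$

\begin{lemma}\label{loj}
The function $\kappa$ has compact sublevel sets and a minimum $\kappa_0>0$. There is $\gamma\in(0,1)$ such that $|\nabla\kappa|\ge c(\kappa-\kappa_0)^{1-\gamma}$ whenever $\kappa-\kappa_0$ is small.
\end{lemma}

\begin{proof}
If $Q(\xi)=0$, then
$$\int(Q^\xi)^2=\int \frac{Q^2(\xi+h)}{|h|^4}\,dh=\int\frac{Q^2(\xi+h)+Q^2(\xi-h)-2Q^2(\xi)}{2|h|^4}\,dh .$$
Since $Q$ is analytic on $S^3$, it extends to a bounded holomorphic function on a strip around $\R^3$. So the last integral is analytic in $\xi\in\R^3$. It is positive on the compact set $\{Q=0\}$. Hence $\kappa$ is analytic on $\mathcal M$ and tends to $+\infty$ as $\nabla Q\to0$. The last assertion is the \L ojasiewicz gradient inequality \cite{Lo}, applied near the compact set $\{\kappa=\kappa_0\}$.
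\end{proof}

The set of \emph{shapes}
$$\mathcal A_k:=\big\{(\xi,A)\in\mathcal M\times SO(3):\ A\mathbf n(\xi)=e_1,\ \ \kappa(\xi)\le\kappa_0+k^{-1-\gamma/2}\big\}$$
is thus a compact three-dimensional manifold, and
\begin{equation}\label{gradk}
|\nabla\kappa|\ge ck^{-1+\gamma/2}\quad\mbox{on }\partial\mathcal A_k .
\end{equation}

\subsection{The parameters of a chain}
A \emph{framed chord} $\omega$ is a chord $(p,q)$ together with a positive orthonormal frame whose third vector is $(q-p)/\ell$. Let $\mathcal B_k$ be the set of framed chords with $(p,q)\in\overline{\mathcal U}$ and $|\ell-\ell_0|\le\ell_0/k$. By \eqref{H} these chords stay in a fixed compact subset of $\mathcal U$. Hence $|\ell-\ell_0|=\ell_0/k$ on $\partial\mathcal B_k$.

Since $\ell-\ell_0$ is smooth and has one sign on $\mathcal U$, we have $|\nabla \ell|^2\le C|\ell-\ell_0|$ on $\mathcal B_k$. Therefore
\begin{equation}\label{tilt}
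\mbox{the chord makes an angle $O(k^{-1/2})$ with the normals to $\partial\Omega$ at $p$ and $q$.}
\end{equation}

Given $\omega$, we use Cartesian coordinates with origin $p$, the given frame, and unit of length $\ell/k$. We also multiply functions by $(\ell/k)^{1/2}$. Then $\Omega$ becomes a domain $\Omega_\omega$ of diameter $O(k)$, the chord becomes $[0,ke_3]$, and $\Phi_\mu$ becomes
$$I(u)=\frac12\int|\nabla u|^2-\frac\eps2\int u^2-\frac16\int u^6,\qquad \eps=\frac{\mu\ell^2}{k^2}.$$
We set
\begin{equation}\label{delta}
\delta:=\frac{4\pi\kappa_0}{3\eta}\,\eps,\qquad \rho(x):=\min(x_3,k-x_3),\qquad z_j:=j-\tfrac12,\qquad \rho_j:=\rho(z_je_3).
\end{equation}
Note that $\delta$ is of order $k^{-2}$.

Let $X_k$ be the space of $v=(m,a,t,b,y)$, where $m_j,a_j,t_j,b_j\in\R$ and $y_j\in\R^2$ for $1\le j\le k$, and $y_1=y_k=0$. Let $\theta\in\R^k$ with $\theta_1=0$. We extend these sequences to $2k$-periodic ones: $m,a,y,\theta$ are even and $t,b$ are odd under $j\mapsto1-j$. For $0\le\tau\le\pi$ with $\tau\in\frac\pi k\mathbb Z$, a hat denotes the coefficient of $\cos\tau z_j$ in an even sequence and of $\sin\tau z_j$ in an odd one. Thus even sequences have no coefficient at $\tau=\pi$, and odd ones have none at $\tau=0$.

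We write $(\nabla y)_j=y_{j+1}-y_j$, take $\ell^2$ norms over one period, and define
$$\|v\|^2=\|m\|_*^2+\|a\|_2^2+\|t\|_2^2+\|\nabla b\|_2^2+\|\nabla y\|_2^2,\qquad
\|m\|_*^2=k\sum_{\tau<\pi}\hat m(\tau)^2\log\frac{2\pi}{\pi-\tau}.$$
Our parameter set is
$$\mathcal P_k:=\big\{(\omega,v,\theta,\beta):\ \omega\in\mathcal B_k,\ \|v\|\le2r,\ \|\nabla\theta\|_2\le R,\ \beta_j=(\xi_j,A_j)\in\mathcal A_k \mbox{ for } 1\le j\le k\big\}.$$
To a point of $\mathcal P_k$ we associate positions and dipoles
$$x_j=(y_j,\,z_j+b_j),\qquad d_j=(1+a_j)e(\theta_j)+t_je_3,\qquad e(\theta)=(\cos\theta,\sin\theta,0).$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\begin{gathered}
|x_j-z_je_3|\le C\|v\|\rho_j^{1/2}\quad(1\le j\le k),\qquad |x_i-x_j-(i-j)e_3|\le C\|v\||i-j|^{1/2},\\
|\theta_i-\theta_j|\le CR\min(|i-j|,k)^{1/2}.
\end{gathered}
\end{equation}

Let $\mathsf R(d)$ be the rotation taking $e_1,e_2$ to the unit vectors in the directions of $d$ and $e_3\times d$. The $j$-th bubble of the chain is
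\begin{equation}\label{Qj}
\begin{gathered}
Q_j(x)=(-1)^j\delta_j^{-1/2}Q^{\xi_j'}\big(O_j^T(x-x_j)/\delta_j\big),\qquad\mbox{where}\\
\delta_j=\delta|d_j|^{2/3}\alpha(\xi_j),\qquad O_j=\mathsf R(d_j)A_j,\qquad \xi_j'=\xi_j+\delta m_j|d_j|^{-1/3}\alpha(\xi_j)\mathbf n(\xi_j).
\end{gathered}
\end{equation}
By \eqref{mom0}, these choices make $\delta^{-3/2}Q_j^5$ act on smooth functions approximately as
$$\langle\nu_j,V\rangle:=(-1)^j\big(m_jV(x_j)+d_j\cdot\nabla V(x_j)\big).$$

\begin{remark}\label{chart}\rm
Near $\mathcal P_k$, the $10k$ variables $(\omega,v,\theta,\beta)$ are local coordinates for the $10k$ parameters \eqref{bubble} of $k$ bubbles in the original domain. Indeed, the map has the following smooth local inverse. The line through the first and last centres determines $p$ and $q$, by transversality, and hence $\delta$. The point $\xi_j'$ determines its projection $\xi_j$ on $\mathcal M$. Then $\delta_j$ and $O_j\mathbf n(\xi_j)$ determine $d_j$. The condition $\theta_1=0$ fixes the frame, and the other variables are read off directly.
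\end{remark}

\section{The finite-dimensional reduction}\label{sec:red}

\subsection{The Green function}
Let $\mathcal G=(-\Delta-\eps)^{-1}$ on $\Omega_\omega$, with Dirichlet conditions, and let $G/4\pi$ be its kernel. Since $\mathcal I$ contains no eigenvalue, scaling shows that $\mathcal G:H^{-1}\to H^1_0$ is uniformly bounded. Let $y^p$ and $y^q$ be the reflections of $y$ in the tangent planes at the two ends of the chord. Put $J(z)=(\cos(\sqrt\eps|z|)-1)/|z|$, so that
\begin{equation}\label{J}
|\nabla^nJ(z)|\le C_n\,\eps|z|^{1-n}\qquad\mbox{for }0<|z|\le Ck .
\end{equation}
By transversality and compactness there is $\varsigma>0$ such that the double cone
$$\Sigma=\{0<x_3<k,\ |x'|<\varsigma\rho(x)\}$$
lies in $\Omega_\omega$, with $\operatorname{dist}(x,\partial\Omega_\omega)\ge c\rho(x)$ on $\Sigma$.

\begin{lemma}\label{green}
We have $|G(x,y)|\le C|x-y|^{-1}$ in $\Omega_\omega\times\Omega_\omega$. If $\varsigma$ is small, then in $\Sigma\times\Sigma$
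$$G(x,y)=\frac1{|x-y|}+J(x-y)-\frac1{|x-y^p|}-\frac1{|x-y^q|}+S(x,y),$$
where
\begin{equation}\label{S}
|\nabla_x^a\nabla_y^bS(x,y)|\le C_{a,b}\,k^{-1}\rho(x)^{-a}\rho(y)^{-b}.
\end{equation}
\end{lemma}

\begin{proof}
We work in the original scale, where the factor $k^{-1}$ disappears. The first bound follows from
$$(-\Delta-\mu)^{-1}=\mathcal G_0+\mu\mathcal G_0^2+\mu^2\mathcal G_0(-\Delta-\mu)^{-1}\mathcal G_0,\qquad \mathcal G_0=(-\Delta)^{-1}.$$
By subtracting the harmonic extension, we also see that solutions of $\Delta h+\mu h=0$ in $\Omega$ satisfy $\|h\|_\infty\le C\max_{\partial\Omega}|h|$.

Let $K(z)=\cos(\sqrt\mu|z|)/|z|$. We claim that
$$\widetilde S(x,y)=G(x,y)-K(x-y)+K(x-y^p)+K(x-y^q)$$
is bounded when $x$ and $y$ lie in a slightly wider cone. This is clear if $y$ is away from $p$ and $q$. Suppose that $y$ is near $p$. Then $y^p\notin\overline\Omega$, the last term is bounded, and the sum of the first three solves $\Delta h+\mu h=0$ in $\Omega$. For $x\in\partial\Omega$, both $|x-y|$ and $|x-y^p|$ are at least $c(|x-p|+|y-p|)$. Moreover, $x$ is within $C|x-p|^2$ of the tangent plane, so
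$$\big||x-y^p|^2-|x-y|^2\big|\le C|x-p|^2|y-p|.$$
Hence $K(x-y)-K(x-y^p)$ is bounded on $\partial\Omega$. The case of $y$ near $q$ is the same, and the claim follows.

The function $\widetilde S$ solves the Helmholtz equation in each variable, so interior estimates give \eqref{S} for it. Finally, $K(x-y^p)-|x-y^p|^{-1}$ satisfies the same bounds, because $|x-y^p|\ge c(\rho(x)+\rho(y))$. The same holds at $q$.
\end{proof}

\subsection{The reduced functional}
Set $G_{ij}=G$ for $i\ne j$, and $G_{ii}=G-|x-y|^{-1}-J(x-y)$. The energy of the chain is
\begin{equation}\label{Psi}
\Psi:=-\sum_{i,j=1}^k\langle\nu_i\otimes\nu_j,G_{ij}\rangle-\frac{3\eta}{\kappa_0}\sum_{j=1}^k\kappa(\xi_j)|d_j|^{4/3}.
\end{equation}
A direction in the parameters is called \emph{admissible} if it keeps $\omega$ fixed and the velocities of all the $x_j,m_j,d_j,\beta_j$ are at most $1$. For a numerical function $f$ of the parameters, $f=O^1(g)$ means that $f$ and its derivatives in all admissible directions are bounded by $Cg$.

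\begin{proposition}\label{red}
There is a function $u\in H^1_0(\Omega)$, depending smoothly on $\mu$ and on the parameters near $\mathcal P_k$, such that $F_\mu:=\Phi_\mu(u)$ has the following properties:
\begin{enumerate}[label=(\roman*),ref=\roman*]
\item\label{red1} $F_\mu=kE+\dfrac{\delta^3}{8\pi}\Big(\Psi+O^1\big(L^{10}/k\big)\Big)$ on $\mathcal P_k$;
\item\label{red2} at every critical point of $F_\mu$ in $\mathcal P_k$, the function $u$ solves \eqref{BN};
\item\label{red3} $\|u-\sum_j1_{B_j}Q_j\|_6=o(1)$ in the rescaled variables, where the $B_j=B(x_j,c_0)$ are disjoint balls of fixed radius.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{CS} we can choose $c_0$ so that the balls $B(x_j,2c_0)$ are disjoint and lie in $\Sigma$. In the original variables, fix a radial cut-off function of radius a small multiple of $1/k$, equal to $1$ near its centre. Let $\chi_j$ be its translate to the $j$-th centre, so that $\operatorname{supp}\chi_j\subset B(x_j,c_0/2)$ after rescaling. We set
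$$f_j=\chi_j^2Q_j^5,\qquad W=\mathcal G\sum_jf_j,\qquad M_j(x)=\delta^{3/2}(\delta+|x-x_j|)^{-2}.$$
The function $W$, and the correction constructed below, depend only on $\mu$ and on the $k$ bubbles in the original domain.

Along a path of parameters with admissible velocity, let
$$\Xi_s(x)=x+\sum_j\tilde\chi_j(x)\big(x_j(s)-x_j(0)\big),$$
where $\tilde\chi_j$ equals $1$ on $B_j$ and is supported in $B(x_j,2c_0)$. For functions of $x$ we put $\mathcal Df=\frac d{ds}f_s\circ\Xi_s|_{s=0}$, and $f=O^1(g)$ means $|f|+|\mathcal Df|\le Cg$. The field $\partial_s\Xi_s$ is bounded in $C^1$ and constant on each $B_j$. So $O^1$ bounds can be integrated.

\smallskip
\emph{Step 1: the approximate solution.} Since $Q(\xi_j')=O^1(\delta)$, we have $Q_j=O^1(M_j)$ on $B_j$. Where $\chi_j\neq1$, the bubble $Q_j$ and its derivative in the frame moving with $x_j$ are bounded by $C\delta^{3/2}|x-x_j|^{-1}$. Note that
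$$\int M_j^4\le C\delta,\qquad \int M_j^6\le C,\qquad \int M_j^5|x-x_j|^n\le C\delta^{n+1/2}\quad(0\le n\le3),$$
and that $M_j\ge c\delta^{3/2}$ on $B_j$. From \eqref{mom0} and \eqref{Qj} we get
$$\int f_j=(-1)^j\delta^{3/2}m_j+O^1(\delta^{5/2}),\qquad \int(x-x_j)f_j=(-1)^j\delta^{3/2}d_j+O^1(\delta^{5/2}).$$
Taylor's formula then gives, for smooth $V$,
\begin{equation}\label{mom}
\int f_jV=\delta^{3/2}\langle\nu_j,V\rangle+O^1\big(\delta^{5/2}\|V\|_{C^3(\operatorname{supp}\chi_j)}\big).
\end{equation}
By Lemma \ref{green} and interior estimates, $\mathcal Gf_j=O^1(\delta^{3/2}|x-x_j|^{-1})$ outside $B_j$. On $B_j$,
$$\mathcal Gf_j-Q_j=\frac1{4\pi}\int G_{jj}(\cdot,y)f_j(y)\,dy+\frac1{4\pi}J*f_j-\Gamma\big((1-\chi_j^2)Q_j^5\big).$$
The three terms are $O^1(\delta^{3/2})$, $O^1(\eps\delta^{3/2})$ and $O^1(\delta^{15/2})$. For the second one we have used that $J$ is $C\eps$-Lipschitz. Summing over the bubbles, we find
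\begin{equation}\label{V}
V_j:=W-Q_j=O^1(\delta^{3/2}L)\ \mbox{ on }B_j,\qquad W=O^1(\delta^{3/2}L)\ \mbox{ outside }\textstyle\bigcup_jB_j .
\end{equation}

We shall use the inequality
\begin{equation}\label{form}
\sum_j\int_{B_j}M_j^4\phi^2\le C\|\phi\|^2 .
\end{equation}
To prove it, consider the operator with blocks $M_i^2\,\Gamma\, M_j^2:L^2(B_j)\to L^2(B_i)$. The diagonal blocks are bounded, by Sobolev's inequality. The others have norm at most $C\delta/|i-j|$. Since $\delta L\to0$, the operator is bounded, and this is equivalent to \eqref{form}.

By \eqref{V}, the residual $\mathcal R=I'(W)=\sum_jf_j-W^5$ is $O^1(L^5\delta^{3/2}M_j^4)$ on $B_j$ and $O^1(L^5\delta^{15/2})$ elsewhere. As $|\Omega_\omega|\le Ck^3$, inequality \eqref{form} yields
\begin{equation}\label{res}
\|\mathcal R\|_{H^{-1}}+\|\mathcal D\mathcal R\|_{H^{-1}}\le CL^5k^{1/2}\delta^2 .
\end{equation}
The same bounds show that $\overline W=|W|+|\mathcal DW|$ satisfies
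\begin{equation}\label{Wbar}
\int\overline W^4\phi^2\le C\|\phi\|^2,\qquad \|\overline W\|_6\le Ck^{1/6}.
\end{equation}

\smallskip
\emph{Step 2: the energy of $W$.} We have $I(W)=\frac12\sum_j\int f_jW-\frac16\int W^6$. Expanding $(Q_j+V_j)^6$ on $B_j$ and using \eqref{V}, we obtain
$$I(W)=kE-\frac12\sum_j\int f_jV_j+O^1(kL^6\delta^4).$$
The derivatives of $G_{ij}$ on $B_i\times B_j$ are $O((1+|i-j|)^{-1})$. So \eqref{mom}, applied in both variables, gives
$$\int f_iV_i=\frac{\delta^3}{4\pi}\sum_j\langle\nu_i\otimes\nu_j,G_{ij}\rangle+\frac1{4\pi}\iint J(x-y)f_i(x)f_i(y)+O^1(L\delta^4).$$
Now $J(z)=-\frac\eps2|z|+O(\eps^2|z|^3)$. The integral $\iint|y-y'|\,Q^\xi(y)^5Q^\xi(y')^5$ is a smooth function of $\xi$. When $Q(\xi)=0$ it equals $-8\pi\int(Q^\xi)^2$, because $(Q^\xi)^5$ then has zero mean and $-|y|/8\pi$ is the fundamental solution of $\Delta^2$. Since $\xi_i'-\xi_i=O^1(\delta)$, it follows that
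$$\frac1{4\pi}\iint J(x-y)f_i(x)f_i(y)=\eps\delta^2\kappa(\xi_i)|d_i|^{4/3}+O^1(\delta^4).$$
With the choice \eqref{delta} of $\delta$, we conclude that
\begin{equation}\label{IW}
I(W)=kE+\frac{\delta^3}{8\pi}\Psi+O^1(kL^6\delta^4).
\end{equation}

\smallskip
\emph{Step 3: the linear problem.} Let $q_j=\sqrt5\chi_jQ_j^2$ and $q=\sum_jq_j$. Fix an orthonormal basis of $\mathcal Z(Q)$, and let $Z_{j,n}$ be its image in $\mathcal Z(Q_j)$ under the transformation that takes $Q$ to $Q_j$. Let $\mathcal Y$ be the space of functions $Y=\sum y_{j,n}\,q_j^2Z_{j,n}$ with real coefficients, and put $|Y|^2=\sum y_{j,n}^2$. Let $\mathcal Y^\perp\subset H^1_0$ be its annihilator.

We claim that for every $h\in H^{-1}$ there is a unique pair $(\phi,Y)\in\mathcal Y^\perp\times\mathcal Y$ such that
\begin{equation}\label{lin}
(-\Delta-\eps-5W^4)\phi=h+Y,\qquad\mbox{and moreover}\qquad\|\phi\|+|Y|\le C\|h\|_{H^{-1}} .
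\end{equation}
By \eqref{V}, $\|5W^4-q^2\|_{3/2}=o(1)$. So it suffices to prove the claim with $q^2$ in place of $5W^4$.

On $\bigoplus_jL^2(\R^3)$ consider the operator $\mathsf B$ with blocks $q_i\mathcal Gq_j$, and the orthogonal projection $\Pi$ onto $\bigoplus_j q_j\mathcal Z(Q_j)$. Write $Y=q\psi$ with $\psi$ in the range of $\Pi$, and set $\varphi=q\phi+\psi$. The problem is then equivalent to
$$(1-\mathsf B-\Pi)\varphi=q\,\mathcal Gh,\qquad \phi=\mathcal G(h+q\varphi),\qquad \psi=\Pi\varphi .$$
As in the proof of \eqref{form}, $\mathsf B$ differs by $O(\delta L)$ from $\bigoplus_jq_j\Gamma q_j$. Removing the cut-offs changes $q_j$ by $o(1)$ in $L^3$. Thus, in operator norm,
\begin{equation}\label{B}
\mathsf B=\bigoplus_j\mathsf B_j+o(1),\qquad \Pi=\bigoplus_j\Pi_j+o(1),
\end{equation}
where $\mathsf B_j=5Q_j^2\Gamma Q_j^2$ and $\Pi_j$ is the projection onto $Q_j^2\mathcal Z(Q_j)=\ker(1-\mathsf B_j)$. The operators $\mathsf B_j$ are compact and selfadjoint, and by conformal invariance they all have the same spectrum. So the operators $1-\mathsf B_j-\Pi_j$ have uniformly bounded inverses. Together with \eqref{form}, this proves the claim.

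\smallskip
\emph{Step 4: the correction.} By \eqref{Wbar}, the terms of $(W+\phi)^5$ that are nonlinear in $\phi$ form a map into $H^{-1}$ with Lipschitz constant $Ck^{1/2}\lambda$ on the ball $\|\phi\|\le\lambda\le1$. The right side of \eqref{res} is $O(L^5k^{-7/2})$. So the contraction principle gives a locally unique pair $(\phi,Y)\in\mathcal Y^\perp\times\mathcal Y$ with
\begin{equation}\label{phi}
I'(W+\phi)=Y,\qquad \|\phi\|+|Y|\le CL^5k^{1/2}\delta^2 .
\end{equation}
It depends smoothly on all the parameters, by the implicit function theorem. We set $u=W+\phi$. Then \eqref{red3} follows from \eqref{V}, and $u$ is smooth by elliptic regularity.

Expanding the energy gives
\begin{equation}\label{exp}
I(W+\phi)-I(W)=\int\mathcal R\phi+\frac12\int\big(|\nabla\phi|^2-\eps\phi^2\big)-\frac16\sum_{n=2}^6\binom6n\int W^{6-n}\phi^n .
\end{equation}
This is $O(kL^{10}\delta^4)$ by \eqref{res}, \eqref{Wbar} and \eqref{phi}.

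To differentiate along an admissible path, we compare $\phi_s$ with $\hat\phi_s=\phi_0\circ\Xi_s^{-1}$. Let $Y_s\in\mathcal Y_s$ have the same coefficients as $Y$. Since $\int Y_s\phi_s=0$ for all $s$, at $s=0$ we have
$$\frac d{ds}\Big(I(W_s+\phi_s)-I(W_s+\hat\phi_s)\Big)=\int Y\,\partial_s(\phi_s-\hat\phi_s)=-\frac d{ds}\int Y_s\hat\phi_s=-\int(\mathcal DY)\,\phi .$$
On $B_j$ we have $q_j^2Z_{j,n}=O^1(\delta^{-1/2}M_j^4)$. So by \eqref{form} the last integral is at most $C|Y|\,\|\phi\|$ in absolute value.

Next write \eqref{exp} for $W_s$ and $\hat\phi_s$, and change variables by $\Xi_s$. Then $\phi$ no longer depends on $s$. By \eqref{res} and \eqref{Wbar}, the derivative of $I(W_s+\hat\phi_s)-I(W_s)$ is at most $C(L^5k^{1/2}\delta^2\|\phi\|+\|\phi\|^2)$ in absolute value. Therefore $I(u)=I(W)+O^1(kL^{10}\delta^4)$. Since $k\delta\le C/k$, this and \eqref{IW} prove \eqref{red1}.

\smallskip
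\emph{Step 5: critical points.} Suppose that $dF_\mu=0$. By Remark \ref{chart}, we may vary the parameters \eqref{bubble} of each bubble freely, keeping the system of coordinates fixed. Write $Y=\sum_jq_j^2Z_j$ with $Z_j\in\mathcal Z(Q_j)$. By Proposition \ref{MW} there is a variation with $\dot Q_j=Z_j$, in which $\dot x_j/\delta$, $\dot\delta_j/\delta$, $\dot O_j$ and $\dot\xi_j'$ are $O(\|Z_j\|)$.

With frozen coefficients, $\|\dot Y\|_{6/5}\le C\sum_j\|Z_j\|^2=C|Y|^2$. Moreover,
$$\dot W=\mathcal G\Big(Y+\sum_j2\chi_j\dot\chi_jQ_j^5\Big),$$
and the last sum is $O(k^{1/2}\delta^{17/2}|Y|)$ in $L^{6/5}$. Using \eqref{B} we get
$$0=\int Y(\dot W+\dot\phi)=\int Y\mathcal GY-\int\dot Y\phi+o(|Y|^2)=(1+o(1))|Y|^2 .$$
Hence $Y=0$, which proves \eqref{red2}.
\end{proof}

\section{The energy of a chain}\label{sec:fin}

\subsection{The chain in a slab}
We first replace $\Omega_\omega$ by the slab $\{0<x_3<k\}$, the operator $-\Delta-\eps$ by $-\Delta$, and $\kappa$ by $\kappa_0$. Denote the corresponding function \eqref{Psi} by $\Psi^0(v,\theta)$. The Green function of the slab is a sum over images. Our even and odd extensions are chosen so that the images of the $\nu_j$, $1\le j\le k$, are exactly the remaining $\nu_j$, $j\in\mathbb Z$. Hence
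$$\Psi^0=\sum_{i=1}^k\sum_{n\ne0}(-1)^{n+1}\mathcal E_{i,i-n}-3\eta\sum_{i=1}^k|d_i|^{4/3},$$
where, with $z=x_i-x_j$,
$$\mathcal E_{ij}=\frac{m_im_j}{|z|}+\frac{(m_id_j-m_jd_i)\cdot z}{|z|^3}+\frac{d_i\cdot d_j}{|z|^3}-\frac{3(d_i\cdot z)(d_j\cdot z)}{|z|^5}.$$
The series converges because $(-1)^jm_j$ has zero mean. By reflection, the sum over $1\le i\le k$ is half of the sum over a period.

For $j=i-n$ write $x_i-x_j=n(e_3+g)$, so that $g=(g',g_3)=(y_i-y_j,\,b_i-b_j)/n$. As $g$ is an average of $|n|$ consecutive differences, for each $n$ we have
\begin{equation}\label{g}
\sum_{i}|g|^2\le C\|v\|^2,\qquad |g|\le C\|v\|\,|n|^{-1/2}.
\end{equation}
Put $\Theta=\theta_i-\theta_j$, $p_i=t_i+e(\theta_i)\cdot g'$ and $p_j=t_j+e(\theta_j)\cdot g'$. The terms of $\mathcal E_{ij}$ of order at most one in $v$ add up to $|n|^{-3}(1+a_i+a_j-3g_3)\cos\Theta$. The term of order two is
\begin{equation}\label{E2}
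\begin{split}
&\frac{m_im_j}{|n|}+\frac{n(m_ip_j-m_jp_i)}{|n|^3}+\frac{t_it_j-3p_ip_j}{|n|^3}\\
&\qquad+\frac{\cos\Theta}{|n|^3}\Big(a_ia_j-3g_3(a_i+a_j)+6g_3^2-\frac32|g'|^2\Big).
\end{split}
\end{equation}
Also $|d_i|^{4/3}=1+\frac43a_i+\frac29a_i^2+\frac23t_i^2+\cdots$. For $\theta=0$ the linear terms cancel: those in $a$ by the definition of $\eta$, and those in $g_3$ by periodicity. So we can write
\begin{equation}\label{taylor}
\Psi^0=\mathcal T(\theta)-3\eta k+\mathcal L_\theta(v)+H_\theta(v)+N_\theta(v),
\end{equation}
where $H_\theta$ is the quadratic part in $v$, $N_\theta$ is the remainder, and
$$\mathcal T(\theta)=\sum_{i,n}\frac{(-1)^{n+1}}{|n|^3}\cos\Theta,\qquad
\mathcal L_\theta(v)=\sum_{i,n}\frac{(-1)^{n+1}}{|n|^3}(\cos\Theta-1)(a_i+a_j-3g_3).$$

\begin{proposition}\label{hess}
There is a splitting $X_k=E_+\oplus E_-$ such that, whenever $\|\nabla\theta\|_2\le R$,
$$H_\theta(v)\ge c\|v\|^2\ \mbox{ on }E_+,\qquad H_\theta(v)\le-c\|v\|^2\ \mbox{ on }E_- .$$
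\end{proposition}

\begin{proof}
We first take $\theta=0$, and we drop the condition $y_1=y_k=0$. Different frequencies do not interact in $H_0$. Consider a single frequency $0<\tau<\pi$, and let $[\,\cdot\,]$ denote twice the mean over $i$, with $j=i-n$. Then $[m_im_j]=\hat m^2\cos n\tau$, likewise for $a$ and $t$, and
\begin{gather*}
[m_it_j-m_jt_i]=-2\hat m\hat t\sin n\tau,\qquad [(m_i-m_j)g_1]=2\hat m\hat y_1\frac{1-\cos n\tau}n,\\
[(t_i+t_j)g_1]=-2\hat t\hat y_1\frac{\sin n\tau}n,\qquad [(a_i+a_j)g_3]=2\hat a\hat b\,\frac{\sin n\tau}n,\\
\big([g_1^2],[g_2^2],[g_3^2]\big)=2\,\frac{1-\cos n\tau}{n^2}\,\big(\hat y_1^2,\hat y_2^2,\hat b^2\big).
\end{gather*}
Here $\hat y_1,\hat y_2$ are the two components of $\hat y$. Introduce
\begin{equation}\label{PU}
P(\tau)=\sum_{n\ge1}(-1)^{n+1}\frac{1-\cos n\tau}{n^5},\qquad U(\tau)=\eta-P''(\tau)=\sum_{n\ge1}(-1)^{n+1}\frac{1-\cos n\tau}{n^3}.
\end{equation}
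Summing \eqref{E2} over $n$, we find $H_0=k\sum_\tau(\mathfrak a_\tau+\mathfrak b_\tau)$, where the terms $\tau=0,\pi$ are counted twice and
\begin{equation}\label{ab}
\begin{aligned}
\mathfrak a_\tau&=\big(\tfrac23\eta-U\big)\hat a^2-6P'\hat a\hat b+12P\hat b^2,\\
\mathfrak b_\tau&=U''\hat m^2-2U'\hat m\hat t+(2U-3\eta)\hat t^2+2(U\hat m+3P'\hat t)\hat y_1-9P\hat y_1^2-3P\hat y_2^2 .
\end{aligned}
\end{equation}
Define
$$\mathbf w_+=\begin{cases}(1,0),&0\le\tau<\pi/2,\\(-1,1),&\pi/2\le\tau<3\pi/4,\\(0,1),&3\pi/4\le\tau\le\pi,\end{cases}
\qquad
\mathbf w_-=\begin{cases}(0,1),&0<\tau<\pi/2,\\(2,1),&\pi/2\le\tau<\pi.\end{cases}$$
Let $E_+$ consist of the $v\in X_k$ such that $y=0$, $\hat a=0$ for $\tau>0$, and $(\hat m,\hat t)\in\R\mathbf w_+$ for all $\tau$. Let $E_-$ consist of the $v\in X_k$ such that $\hat m,\hat t,\hat a,\hat b$ vanish at $\tau=0,\pi$, while
$$\hat b=\frac{P'}{4P}\,\hat a,\qquad (\hat m,\hat t)\in\R\mathbf w_-\qquad\mbox{for }0<\tau<\pi .$$
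In $E_-$ the component $y$ is arbitrary. Then $X_k=E_+\oplus E_-$. Lemma \ref{trig} gives both inequalities for $H_0$, and the second one holds without the condition $y_1=y_k=0$.

For general $\theta$, rotate each difference $y_{l+1}-y_l$ by the angle $-(\theta_l+\theta_{l+1})/2$. The rotated differences form a periodic sequence, odd under $l\mapsto-l$. So they are the differences of an even periodic sequence $\tilde y$. Let $\tilde v$ be $v$ with $y$ replaced by $\tilde y$, so that $\|\tilde v\|=\|v\|$.

The first term of \eqref{E2} involves neither $\theta$ nor $y$. The others have coefficients $O(n^{-2})$. By \eqref{CS}, the angles $\theta_l$ with $l$ between $i$ and $j$ differ by at most $CR|n|^{1/2}$. Hence
$$|H_\theta(v)-H_0(\tilde v)|\le CR\sum_{n\ge1}n^{-3/2}\|v\|^2=o(\|v\|^2),$$
and the result follows.
\end{proof}

\begin{lemma}\label{slab}
Let $v=v_++v_-$ with $v_\pm\in E_\pm$ and $\|v_\pm\|\le r$, and let $\|\nabla\theta\|_2\le R$. Then:
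\begin{enumerate}[label=(\roman*),ref=\roman*]
\item\label{s1} $\Psi^0=-\eta k+o(1)$;
\item\label{s2} $\partial_v\Psi^0[v_+-v_-]\ge c(\|v_+\|^2+\|v_-\|^2)-o(r^2)$;
\item\label{s3} $\partial_\theta\Psi^0[\theta]\le-c\|\nabla\theta\|_2^2+o(R^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $n$ we have $\sum_i\Theta^2\le CR^2\min(|n|,k)^2$, and $|a_i|,|g|\le C\|v\|$. Therefore
\begin{equation}\label{L}
|\mathcal T(\theta)-2\eta k|\le CR^2L,\qquad |\mathcal L_\theta(v)|+|\partial_\theta\mathcal L_\theta(v)[\theta]|\le CR^2L\|v\| .
\end{equation}
Next we claim that
\begin{equation}\label{N}
|\partial_vN_\theta[h]|\le C\|v\|^2\|h\|\qquad\mbox{for }h\in X_k .
\end{equation}
The part of $N_\theta$ that comes from the first term of $\mathcal E_{ij}$ is $\pm m_im_j|n|^{-1}(|e_3+g|^{-1}-1)$. It is handled by the second bound in \eqref{g}, since $\sum n^{-3/2}<\infty$. Every other part is $O(n^{-2})$ times a function that vanishes to third order in $g$ and in the values of $m,a,t$ at $i$ and $j$. These quantities are square summable in $i$, uniformly in $n$. This proves \eqref{N}.

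By \eqref{ab} we have $|H_0(\tilde v)|\le C\|v\|^2$, so \eqref{s1} follows from \eqref{taylor}. Also $\partial_vH_\theta[v_+-v_-]=2H_\theta(v_+)-2H_\theta(v_-)$. Since $R^2L+r^2=o(r)$, Proposition \ref{hess}, \eqref{L} and \eqref{N} give \eqref{s2}.

We turn to \eqref{s3}. The terms of $H_\theta+N_\theta$ that depend on $\theta$ have coefficients $O(n^{-2})$ and vanish to second order in $v$. Hence
$$|\partial_\theta(H_\theta+N_\theta)[\theta]|\le C\|\theta\|_\infty r^2\le Ck^{1/2}Rr^2=o(R^2).$$
By \eqref{L}, the contribution of $\mathcal L_\theta$ is also $o(R^2)$. It remains to consider
$$\partial_\theta\mathcal T[\theta]=-\sum_{n\ge1}\frac{(-1)^{n+1}}{n^3}\sum_{i=1}^{2k}\Theta\sin\Theta .$$
If $\Theta\sin\Theta$ is replaced by $\Theta^2$, this becomes $-2k\sum_\tau U(\tau)\hat\theta(\tau)^2$, which is at most $-c\|\nabla\theta\|_2^2$ by Lemma \ref{trig}. The errors $\mathsf e_n=\sum_i(\Theta\sin\Theta-\Theta^2)$ satisfy
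$$|\mathsf e_n|\le Cn^3R^4,\qquad |\mathsf e_n|\le Cn^2R^2,\qquad |\mathsf e_{n+1}-\mathsf e_n|\le CnR^2 .$$
We use the first bound for $n\le1/R$. For $n>1/R$ we group consecutive terms in pairs and use the other two. This gives $\sum_n(-1)^nn^{-3}\mathsf e_n=O(R^3)$, and the proof is complete.
\end{proof}

\subsection{The effect of the domain}

\begin{lemma}\label{dom}
On $\mathcal P_k$, the function $\Psi^1=\Psi-\Psi^0$ satisfies
$$\Psi^1=o(1),\qquad |\partial_v\Psi^1[h]|\le o(r)\|h\|\quad\mbox{for }h\in X_k,\qquad \partial_\theta\Psi^1[\theta]=o(R^2).$$
\end{lemma}

\begin{proof}
Replacing $\kappa$ by $\kappa_0$ changes $\Psi$ by $O(k^{-\gamma/2})$ and $\partial_v\Psi[h]$ by $O(k^{-1/2}\|h\|)$. It does not change $\partial_\theta\Psi$.

For the slab, the decomposition of Lemma \ref{green} holds with $J=0$, with the reflections in the planes $x_3=0$ and $x_3=k$, and with a remainder $S^0$ satisfying \eqref{S}. Indeed, $S^0$ is the sum of the distant images, grouped in pairs. So we have to estimate $\sum_{i,j}\langle\nu_i\otimes\nu_j,K\rangle$ for the following kernels $K$:
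\begin{itemize}
\item $\widehat S=S-S^0+J(x-y)$, where $J$ is omitted if $i=j$;
\item $T_p$ and $T_q$, the differences between the image term of $\Omega_\omega$ and that of the slab, at each end.
\end{itemize}

Each sum has a charge--charge, a charge--dipole and a dipole--dipole part, according to the number of factors $m$ and $d$. Differentiating in a direction $h$ with $\|h\|\le1$ has one of three effects. It replaces $m$ by a sequence $\dot m$ with $\|\dot m\|_*\le1$, or it replaces the $d_j$ by bounded vectors, or it differentiates the kernel. The last effect does not worsen the bounds on the kernel used below, because $|\dot x_j|\le C\rho_j$ and $|\dot x_i-\dot x_j|\le C|i-j|$ by \eqref{CS}. Differentiating in the direction $\theta$ replaces the $d_j$ by vectors of length at most $Ck^{1/2}R$.

\smallskip
\emph{The kernel $\widehat S$.} By \eqref{J} and \eqref{S}, the three parts are bounded by
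$$C\|m\|_2^2,\qquad Ck^{-1/2}L\|m\|_2,\qquad Ck^{-1}L^2 .$$
So the value is $o(1)$, and the derivative in the direction $\theta$ is $O(RrL+k^{-1/2}RL^2)=o(R^2)$. In the direction $h$ all the terms are $O(r^2+k^{-1/2}L+k^{-1}L^2)=o(r)$, except for those that contain both $m$ and $\dot m$. For these we need the logarithm in $\|m\|_*$.

Fix $j$ and set $s_i=k\widehat S(x_i,x_j)$ for $1\le i\le k$. Then $|s_i|\le C$ and $|s_{i+1}-s_i|\le C/\rho_i$. So the odd periodic extension of $s$ satisfies $\|s\|_2\le Ck^{1/2}$ and $\|\nabla s\|_2\le C$. In particular, its part with frequencies above $k^{-1/4}$ has norm at most $Ck^{1/4}$.

The odd sequence $(-1)^im_i$ has frequencies $\pi-\tau$. Its part with frequencies below $k^{-1/4}$ therefore has norm at most $CL^{-1/2}\|m\|_*$. Hence $|\sum_i(-1)^im_is_i|\le C(k/L)^{1/2}\|m\|_*$, and
$$\Big|\sum_{i,j}(-1)^{i+j}m_i\dot m_j\widehat S(x_i,x_j)\Big|\le CL^{-1/2}\|m\|_*\|\dot m\|_2=o(r).$$
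The same holds with $m$ and $\dot m$ exchanged.

\smallskip
\emph{The kernels $T_p$ and $T_q$.} We treat $T_p$. Let $\mathbf n_p=(\vartheta,\sqrt{1-|\vartheta|^2})$ be the inner normal at $p$. By \eqref{tilt}, $|\vartheta|\le Ck^{-1/2}$. Since
$$|x-y^p|^2=|x-y|^2+4(x\cdot\mathbf n_p)(y\cdot\mathbf n_p),$$
the kernel $T_p$ is smooth in $\vartheta$ and vanishes for $\vartheta=0$. Its derivatives of order $n$ in $(x,y)$ are $O(|\vartheta|(\rho(x)+\rho(y))^{-1-n})$. Its derivatives in $\vartheta$ satisfy the same bounds without the factor $|\vartheta|$.

Using Hilbert's inequality for the first part, we bound the three parts by $C|\vartheta|\|m\|_2^2$, $C|\vartheta|\|m\|_2$ and $C|\vartheta|$. So the value and the derivative in the direction $h$ are $O(k^{-1/2})=o(r)$.

Let $\mathcal J(v,\vartheta)$ be the derivative in the direction $\theta$. The same bounds give
$$|\mathcal J(v,\vartheta)-\mathcal J(0,\vartheta)|\le C\|\theta\|_\infty|\vartheta|\,\|v\|.$$
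For $v=0$, the rotation by $\pi$ about the axis fixes every $x_j$ and changes the signs of $\vartheta$ and of all the $d_j$. The energy is quadratic in $d$, so $\mathcal J(0,\cdot)$ is even. Hence $|\mathcal J(0,\vartheta)|\le C\|\theta\|_\infty|\vartheta|^2$. Altogether $|\mathcal J|\le CRr=o(R^2)$.
\end{proof}

\subsection{Proof of Theorems \ref{THM1} and \ref{THM2}}
We apply Lemma \ref{minimax} with $\mathcal B=\mathcal B_k$ and
\begin{gather*}
N_+=\{v_+\in E_+:\|v_+\|\le r\},\\
N_-=\{v_-\in E_-:\|v_-\|\le r\}\times\{\theta:\ \theta_1=0,\ \|\nabla\theta\|_2\le R\}\times(\mathcal A_k)^k .
\end{gather*}
The set $\mathcal N\subset\mathcal P_k$ does not depend on $\mu$. For fixed $\omega$, the derivatives of $F_\mu$ have the same sign as those of
$$\widetilde F:=8\pi\delta^{-3}(F_\mu-kE)=\Psi^0+\Psi^1+O^1(L^{10}/k).$$
The directions $v_+-v_-$ and $\theta$ become admissible after division by $Ck^{1/2}r$ and $Ck^{1/2}R$, respectively. So the last term contributes $o(r^2)$ and $o(R^2)$ to the corresponding derivatives. Lemmas \ref{slab} and \ref{dom} now give:
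\begin{itemize}
\item if $\|v_+\|=r$ or $\|v_-\|=r$, then $\partial_v\widetilde F[-v_++v_-]\le-cr^2$;
\item if $\|\nabla\theta\|_2=R$, then $\partial_\theta\widetilde F[\theta]\le-cR^2$.
\end{itemize}
If $\beta_j\in\partial\mathcal A_k$, we move $\beta_j$ along a bounded lift of $\nabla\kappa/|\nabla\kappa|$. By \eqref{Psi} and \eqref{gradk}, the derivative of $\widetilde F$ in this direction is at most $-ck^{-1+\gamma/2}+CL^{10}/k<0$.

These vectors act on different groups of variables. At a given boundary point, the sum of those that apply satisfies \eqref{F1}.

By the same lemmas $\widetilde F=-\eta k+o(1)$ on $\mathcal N$. In view of \eqref{delta}, this means that
\begin{equation}\label{val}
F_\mu=kE-\Lambda\mu^3\ell^6k^{-6}\big(k+o(1)\big),\qquad\Lambda:=\frac{8\pi^2\kappa_0^3}{27\eta^2}.
\end{equation}

Suppose that $\ell_0$ is a maximum in \eqref{H}, and take $\omega_0$ of length $\ell_0$. On $\partial\mathcal B_k$ we have $\ell=\ell_0(1-1/k)$, so that $\ell^6(k+o(1))=\ell_0^6(k-6+o(1))$. Hence \eqref{F2} holds, and we set $c_k(\mu):=c(F_\mu)$.

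If $\ell_0$ is a minimum, then \eqref{F2} holds for $-F_\mu$. Reversing the vectors above shows that \eqref{F1} holds for $-F_\mu$, with the roles of $N_+$ and $N_-$ exchanged. In this case we set $c_k(\mu):=-c(-F_\mu)$.

In both cases $c_k$ is continuous, because $F_\mu$ is jointly continuous on $\mathcal I\times\mathcal N$. By Lemma \ref{minimax} and Proposition \ref{red}, $c_k(\mu)$ is the energy of a solution $u_{k,\mu}$ of \eqref{BN}. By Proposition \ref{red} \eqref{red3} this solution changes sign, since $Q$ does. The same statement and \eqref{CS} give assertion (3) of Theorem \ref{THM2}. Assertion (2) follows from \eqref{val}, since $\ell=\ell_0+O(1/k)$.

Theorem \ref{THM1} is obtained by taking $\mathcal I=\{\mu\}$ and letting $k\to\infty$. \qed

\appendix
\section{Inequalities for trigonometric series}

We use the notation \eqref{PU} and \eqref{ab}, and the vectors $\mathbf w_\pm$ from the proof of Proposition \ref{hess}.

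\begin{lemma}\label{trig}
There are $c,C>0$ such that:
\begin{enumerate}[label=(\roman*),ref=\roman*]
\item\label{t1} on $[0,\pi]$, both $P$ and $U$ lie between $c\tau^2$ and $C\tau^2$, and $P'^2\le2\eta P$;
\item\label{t2} if $0<\tau<\pi$ and $\hat b=\hat aP'/(4P)$, then $\mathfrak a_\tau\le-c(\hat a^2+\tau^2\hat b^2)$;
\item\label{t3} if $0\le\tau\le\pi$, $(\hat m,\hat t)=\mathbf w_+$ and $\hat y=0$, then $\mathfrak b_\tau\ge c$;
\item\label{t4} if $0<\tau<\pi$ and $(\hat m,\hat t)=s\,\mathbf w_-$, then $\mathfrak b_\tau\le-c\big(s^2\log\frac{2\pi}{\pi-\tau}+\tau^2|\hat y|^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $U''=\log(2\cos\frac\tau2)$, which is decreasing and vanishes at $2\pi/3$. Since $U'$ vanishes at $0$ and $\pi$, it is concave and positive on $(0,\pi)$, with its maximum at $2\pi/3$. So $U$ increases, and $P''=\eta-U$ decreases from the value $\eta$. Thus $P'$ is also concave and positive on $(0,\pi)$. Writing $P'^2=2\int_0^\tau P'P''$, we obtain
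\begin{equation}\label{PP}
2PP''\le P'^2\le2\eta P .
\end{equation}
This proves \eqref{t1}. It also shows that $P'/\sqrt P$ and $P'/P$ are nonincreasing.

In \eqref{t2} we have
$$\mathfrak a_\tau=\Big(P''-\frac\eta3-\frac{3P'^2}{4P}\Big)\hat a^2\le-\frac\eta3\hat a^2$$
by \eqref{PP}, and $\tau^2\hat b^2\le C\hat a^2$ by \eqref{t1}.

For the remaining assertions we need $\eta=0.9015\ldots$, $U(\pi)=\frac74\zeta(3)=2.1035\ldots$, the bound $P'\le\zeta(4)<1.09$, and the following values of the series:
$$\begin{array}{c|ccccc}
\tau&U''&U'&U&P'&P\\ \hline
\pi/2&0.3465\ldots&0.9159\ldots&\frac78\eta=0.7888\ldots&0.9889\ldots&\frac{465}{512}\zeta(5)=0.9417\ldots\\[2pt]
2\pi/3&0&1.0149\ldots&\frac{13}{12}\zeta(3)=1.3022\ldots&0.9158\ldots&\frac{605}{432}\zeta(5)=1.4521\ldots
\end{array}$$

\smallskip
\eqref{t3} For $\tau<\pi/2$ we have $\mathfrak b_\tau=U''>0.34$. On $[\pi/2,3\pi/4]$ we have $U''\ge\log(2\cos\frac{3\pi}8)>-0.27$, and hence $U'>0.91$. So on this interval
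$$\mathfrak b_\tau=U''+2U'+2U-3\eta>-0.27+1.82+1.56-2.71>0 .$$
For $\tau\ge3\pi/4$ we have $U>1.302+0.91\cdot\frac\pi{12}>1.54$, so $\mathfrak b_\tau=2U-3\eta>0.37$.

\smallskip
\eqref{t4} Let $\mathbf w_-=(w,1)$ and $D=wU+3P'$. Completing the square gives
$$\mathfrak b_\tau=f(\tau)s^2-9P\Big(\hat y_1-\frac{sD}{9P}\Big)^2-3P\hat y_2^2,\qquad f=w^2U''-2wU'+2U-3\eta+\frac{D^2}{9P}.$$
By \eqref{t1}, $D^2/P$ is bounded. So it suffices to prove that $f\le-c\log\frac{2\pi}{\pi-\tau}$.

For $\tau<\pi/2$ we have $w=0$ and $f=-\varphi/P$, where $\varphi=P(2P''+\eta)-P'^2$. Now $\varphi(0)=0$ and $\varphi'=P(\eta P'/P-2U')$. The last factor is decreasing on $(0,\pi/2]$ and positive near $0$. Moreover,
$$\varphi(\pi/2)=\tfrac54\eta P(\pi/2)-P'(\pi/2)^2>1.06-0.98>0 .$$
Hence $\varphi>0$ on $(0,\pi/2]$. Since $f(0^+)=-\eta$, we get $f\le-c$ on this interval.

For $\tau\ge\pi/2$ we have $w=2$ and
$$f=h-3\eta+\Big(\frac{2U}{3\sqrt P}+\frac{P'}{\sqrt P}\Big)^2,\qquad h=4U''-4U'+2U .$$
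The function $2\tan\frac\tau2+4U''$ has derivative $(\tan\frac\tau2-1)^2$. So it is at least $4\log2$, which exceeds $2U'$. Therefore $h'=2U'-2\tan\frac\tau2-4U''<0$. From the table, $h(\pi/2)<-0.69$ and $h(2\pi/3)<-1.45$.

On $[\pi/2,2\pi/3]$ we have $2U'P>1.7>UP'$, so $U/\sqrt P$ is increasing there. The quantity in parentheses is then less than $0.73+1.02=1.75$, and
$$f<-0.69-2.70+3.07<0 .$$
On $[2\pi/3,\pi)$ the same quantity is less than $\frac23\cdot\frac{2.104}{1.205}+0.761<1.93$, and
$$f<-1.45-2.70+3.73<0 .$$
Finally, $f=4\log(\pi-\tau)+O(1)$ as $\tau\to\pi$. This completes the proof.
\end{proof}

\end{document}
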